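\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

\title{Complex hyperbolic quasi-Fuchsian groups\\ exist in every component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Toledo invariant labels the components of the space of representations of a closed surface group in $PU(n,1)$. We prove that every component contains a discrete, faithful, convex cocompact representation, for every genus $g\ge2$ and every $n\ge2$. For $n=2$ the quotients are disc bundles, and every Euler number from $1-g$ to $2g-2$ occurs. We also determine the possible pairs (Euler number, Toledo invariant) whenever the Euler number is at least $C-g$, for a universal constant $C$. The construction is explicit and needs no computer.
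\end{abstract}

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$. Call a representation $\rho\colon\pi_1\Sigma\to PU(n,1)$ \emph{quasi-Fuchsian} if it is faithful and its image is discrete and convex cocompact. Every representation has a \emph{Toledo invariant} $\tau$, which satisfies \cite{T}
\begin{equation}\label{range}
\tau\in\frac{2}{n+1}\,\Z,\qquad |\tau|\le 2g-2 .
\end{equation}
Two representations lie in the same connected component of $\mathrm{Hom}(\pi_1\Sigma,PU(n,1))$ if and only if they have the same $\tau$. See \cite{X} for $n=2$ and \cite{BGG,BGGH} in general. When $n=1$, only the two extreme components contain discrete embeddings \cite{G1}.

For the ideal triangle groups in $PU(2,1)$, the work of Goldman--Parker \cite{GP} and Schwartz \cite{S0,S1} says exactly which representations are discrete embeddings. For closed surface groups, even the first question has been open: which components contain a discrete embedding? The surveys \cite{PP,K} describe the subject.

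The known answers for $n=2$ are as follows. Goldman, Kapovich and Leeb \cite{GKL} realized the even integer values of $\tau$. These account for $2g-1$ of the $6g-5$ components. Anan'in, Grossi and Gusevskii \cite{AGG} found the first examples with $\tau\notin\Z$. Further examples, for particular pairs $(g,\tau)$, are in \cite{AG,BG}. Bronstein \cite{B} realized $|\tau|=2g-2-2d/3$ when $g$ is large compared to $d$. We answer the question in full.

\begin{theorem}\label{A}
Let $g\ge2$ and $n\ge2$. Every $\tau$ satisfying \eqref{range} is the Toledo invariant of a quasi-Fuchsian representation. Thus every component of $\mathrm{Hom}(\pi_1\Sigma,PU(n,1))$ contains one.
\end{theorem}

A companion problem asks which disc bundles carry complex hyperbolic structures. By a \emph{complex hyperbolic disc bundle} we mean the quotient of $\C\mathbf H^2$ by a quasi-Fuchsian group, with its boundary at infinity attached, when this is diffeomorphic to a closed $2$--disc bundle over $\Sigma$. Its Euler number $e$ is taken with respect to the complex orientation.

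\begin{theorem}\label{B}
Let $g\ge2$ and $n=2$. For each $\tau$ satisfying \eqref{range} there is a complex hyperbolic disc bundle with Toledo invariant $\tau$ and
\begin{equation}\label{euler}
e=2g-2-\tfrac32|\tau| .
\end{equation}
This is the largest possible value of $e$, given $\tau$. In particular, every integer $e$ with $1-g\le e\le 2g-2$ occurs, and no larger one does.
\end{theorem}

Reversing the orientation of a bundle changes the sign of $e$. So every disc bundle in the Milnor--Wood range $|e|\le2g-2$ has a complete complex hyperbolic metric on its interior, and every circle bundle in this range has a spherical CR uniformization. The case $e=0$ is the main result of \cite{AG}. Relation \eqref{euler} was observed for the examples of \cite{AGG}.

Smaller values of $e$ occur too. Define
\begin{equation}
d_\pm=\tfrac12\left(2g-2-e\pm\tfrac32\tau\right).
\end{equation}

\begin{theorem}\label{C}
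There is a constant $C$ with the following property. Let $g\ge2$ and $e\ge C-g$. A complex hyperbolic disc bundle with invariants $(g,e,\tau)$ exists if and only if $d_+$ and $d_-$ are non-negative integers.
\end{theorem}

We do not compute $C$, and we do not know whether $e<1-g$ ever occurs.

Theorem \ref{A} also has a consequence in higher rank.

\begin{corollary}\label{D}
For $k\ge3$, every component of $\mathrm{Hom}(\pi_1\Sigma,PGL(k,\C))$ contains a projective Anosov representation.
\end{corollary}

Here is the idea of the proof. Gusevskii--Parker \cite{GuP} and Falbel--Koseleff \cite{FK} found discrete representations of the modular group whose Toledo invariant varies continuously; see also \cite{FP}. In those groups the cusp element is parabolic. We use a different path in the same representation variety. Along our path the cusp element is loxodromic, and a short ping-pong argument proves discreteness. The key step is to show that the bisector built on the axis of this element cuts off a precisely invariant half-space. Removing the translates of the half-space gives compact blocks whose Toledo invariants fill an interval. A suitable block can be glued to itself whenever its Toledo invariant satisfies \eqref{range}.

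Gluing along hypersurfaces around a closed geodesic, and using a totally real piece as we do for Theorem \ref{C}, are ideas from \cite{GKL}.

The paper is arranged as follows.
\begin{itemize}
\item Section 2: background;
\item Section 3: the blocks;
\item Section 4: proofs of Theorems \ref{A} and \ref{B} and Corollary \ref{D};
\item Section 5: proof of Theorem \ref{C}.
\end{itemize}
The key step rests on two inequalities, which we prove in Sections 6 and 7.

\section{Background}

\subsection{Complex hyperbolic geometry}

We refer to \cite{G} for the basic facts. Give $\C^{n,1}$ the Hermitian form
$$\ip zw=-z_0\overline w_0+z_1\overline w_1+\dots+z_n\overline w_n .$$
The negative lines form $X=\C\mathbf H^n$, which is the open unit ball in the chart $z_0=1$. Let $\overline X$ be the closed ball. We scale the metric to have holomorphic sectional curvature $-4$, and write $\omega$ for the K\"ahler form.

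A discrete group $\Gamma$, with domain of discontinuity $\Omega\subset\partial X$, is \emph{convex cocompact} if $(X\cup\Omega)/\Gamma$ is compact.

\subsection{Coordinates about an axis}\label{coords}

Let $A\in U(n,1)$ be loxodromic. It has null eigenvectors $q^\pm$, with eigenvalues $e^{\pm\ell+i\varphi}$ and $\ell>0$. We normalize so that $\ip{q^+}{q^-}=-1$. Each point of $\overline X-\{q^\pm\}$ has a unique lift
\begin{equation}
e^{(x+i\theta)/2}q^++e^{-(x+i\theta)/2}q^-+y,
\end{equation}
where $x\in\R$, $|\theta|\le\pi/2$, $y\perp q^\pm$ and $|y|^2\le2\cos\theta$. The coordinates $(x+i\theta,y)$ are holomorphic. In them,
\begin{equation}\label{action}
A(x,\theta,y)=(x+2\ell,\theta,Vy),
\end{equation}
where $V$ is $e^{-i\varphi}$ times the restriction of $A$ to $\{q^\pm\}^\perp$. We call $V$ the \emph{twist}, and we call $A$ \emph{pure} if $V=1$.

The axis of $A$ is the set where $\theta=0$ and $y=0$. The hypersurface $\theta=0$ is a bisector. The closures of its two sides are the \emph{half-spaces} of $A$. If we write vectors as $\alpha q^++\beta q^-+y$, the half-spaces are given by $\pm\im(\alpha\overline\beta)\ge0$.

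For any unitary map $K$ of $\{q^\pm\}^\perp$, the map
\begin{equation}\label{flip}
J_K(x,\theta,y)=(-x,-\theta,Ky)
\end{equation}
belongs to $PU(n,1)$ and swaps the two half-spaces. It conjugates $A$ to $A^{-1}$ provided that $KVK^{-1}=V^{-1}$.

\subsection{The Toledo invariant}

Given a compact oriented surface $S$ mapped into a complex hyperbolic manifold, set
$$\tau(S)=\frac2\pi\int_S\omega .$$
When $S$ is closed, this is the Toledo invariant of the induced representation. When $S$ is a piece of a complex line with geodesic boundary, Gauss--Bonnet gives $\tau(S)=-\chi(S)$.

The tautological line bundle of $X$ has first Chern form $\omega/\pi$. The tangent bundle has first Chern form $-(n+1)\omega/\pi$. So, for a closed surface in a complex hyperbolic manifold $M$,
\begin{equation}\label{chern}
c_1(TM)[S]=-\tfrac{n+1}2\,\tau(S).
\end{equation}

Along an axis, the lift $e^{x/2}q^++e^{-x/2}q^-$ is a parallel section of the tautological bundle. Suppose that $S$ lies in the quotient of $X$ by a subgroup of $U(n,1)$. Suppose also that its oriented boundary consists of closed geodesics, whose elements have eigenvalues $e^{\pm\ell_j+i\varphi_j}$. Comparing curvature with holonomy gives
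\begin{equation}\label{hol}
\exp(\pi i\,\tau(S))=\exp\Big(\pm i\sum_j\varphi_j\Big),
\end{equation}
with a sign that depends only on conventions.

\subsection{Gluing}

\begin{lemma}[Gluing Lemma]
Let $\overline M$ be a compact connected manifold with boundary. Suppose it has an atlas of charts onto open subsets of $\overline X$, with transition maps in $PU(n,1)$. Then the holonomy representation of $\pi_1\overline M$ is faithful, its image $\Gamma$ is discrete and convex cocompact, and $\overline M=(X\cup\Omega)/\Gamma$.
\end{lemma}

\begin{proof}
A path which converges to a point of $\partial\overline M$ has infinite length, as one sees in a chart. Since $\overline M$ is compact, its interior $M$ is complete. Hence the developing map identifies the universal cover of $M$ with $X$, and the holonomy is discrete and faithful.

On the universal cover of $\overline M$, the developing map is a local homeomorphism which is injective on a dense open set. So it is injective. Its image has the form $X\cup\Omega'$, and $\Gamma$ acts on this open set properly and cocompactly. In particular $\Omega'\subset\Omega$. The set $(X\cup\Omega')/\Gamma$ is compact and dense in the Hausdorff space $(X\cup\Omega)/\Gamma$, so the two are equal.
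\end{proof}

\section{The blocks}

Throughout this section $n=2$.

\subsection{A path of modular groups}\label{path}

Let $\varphi\in(0,\pi/6]$, and define
\begin{equation}\label{st}
u=\tan\varphi,\qquad s=\frac{4u^3}{1+u^2},\qquad t=\frac{3u}{3+2u^2}.
\end{equation}
As $\varphi$ increases to $\pi/6$, the number $s$ increases to $1/\sqrt3$. Define $a,b\ge0$ by
$$a^2+b^2=1,\qquad b^2-a^2=\sqrt3\,s .$$
Let $\zeta=e^{2\pi i/3}$, and put
\begin{equation}
p=\frac{(2,a,b)}{\sqrt3},\qquad Rz=-z-2\ip zp\,p,\qquad E=\diag(1,\zeta,\overline\zeta),\qquad T=RE .
\end{equation}
Here $\ip pp=-1$, and $R$ is the reflection in the point $p$. Both $R$ and $E$ lie in $SU(2,1)$, and $R^2=E^3=1$. So we have a representation of the modular group $G=\Z/2*\Z/3$. We use the same letters for elements of $G$ and for their images.

We have
\begin{equation}\label{mean}
a^2\zeta+b^2\overline\zeta=-\tfrac12-\tfrac32is,\qquad \ip{Ep}p=-\tfrac32-\tfrac12is .
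\end{equation}
Hence $\tr T=-2\ip{Ep}p=3+is$. Define $\ell>0$ by
$$\cosh\ell=\frac2{\cos\varphi}-\cos\varphi .$$
Then $2e^{i\varphi}\cosh\ell+e^{-2i\varphi}=3+is$. The trace of an element of $SU(2,1)$ determines its characteristic polynomial. So $T$ is loxodromic, with eigenvalues $e^{\pm\ell+i\varphi}$ and $e^{-2i\varphi}$. Its twist is $e^{-3i\varphi}$.

The group $G$ also acts on the Farey triangulation. Let $E$ rotate the triangle $\Delta$, let $R$ reverse its edge $\sigma_0$, and put $\sigma_j=E^j\sigma_0$. Then $T$ generates the stabilizer of the vertex $v_0$ of $\Delta$ opposite to $\sigma_1$.

\subsection{Ping-pong}\label{pp}

Let $o=(1,0,0)$, so that $Eo=o$ and $Ro=(5,4a,4b)/3$. Define
$$W_j=\{z\in\overline X:\ |\ip z{E^jRo}|\le|\ip zo|\}.$$
For $z=(1,z_1,z_2)$, put
\begin{equation}\label{wj}
w_j=a\zeta^{-j}z_1+b\zeta^jz_2 .
\end{equation}
Then $W_j$ is given by $|5-4w_j|\le3$. On $W_j$ we therefore have $\re w_j\ge1/2$, with equality only if $w_j=1/2$.

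\begin{lemma}
The sets $W_0,W_1,W_2$ are pairwise disjoint.
\end{lemma}

\begin{proof}
By symmetry it is enough to consider $z\in W_0\cap W_2$. We have $w_0+w_1+w_2=0$ and $|w_1|\le1$. This forces $w_0=w_2=1/2$ and $w_1=-1$. The last equation is a case of equality in the Cauchy--Schwarz inequality, and gives $(z_1,z_2)=-(a\zeta,b\overline\zeta)$. By \eqref{mean}, $w_0=\frac12+\frac32is$. This is a contradiction, because $s>0$.
\end{proof}

The group $G$ acts simply transitively on the \emph{sides} of Farey edges, that is, on the half-planes they bound. Assign $W_0$ to the side of $\sigma_0$ away from $\Delta$, and extend equivariantly. This assigns a set $W(\sigma)\subset\overline X$ to every side $\sigma$.

The sets assigned to the two sides of an edge cover $\overline X$ and meet in a \emph{wall}. By the lemma and induction, if $\sigma'$ is properly contained in $\sigma$, then $W(\sigma')$ lies in the interior of $W(\sigma)$.

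Let $D$ be the compact set on which $|5-4w_j|\ge3$ for all $j$. Its translates, the \emph{tiles}, are indexed by the Farey triangles. Two distinct tiles meet only if their triangles share an edge, and then they meet along the wall. So the union $\mathcal U$ of the tiles is open in $\overline X$, and $G$ acts properly and cocompactly on $\mathcal U$.

A point outside $\mathcal U$ is separated from $o$ by infinitely many walls. The three walls of $D$ are disjoint compact subsets of $\overline X$, so they are a positive distance apart in $X$. Hence $X\subset\mathcal U$.

\subsection{The half-spaces}

Consider the Hermitian form
\begin{equation}\label{hdef}
h(z)=-\re\Big[(1+it)\Big(\ip{Tz}z-\tfrac13(\tr T)\ip zz\Big)\Big],
\end{equation}
and let $H=\{z\in\overline X: h(z)\le0\}$.

\begin{lemma}
$H$ is the half-space $\theta\ge0$ of $T$.
\end{lemma}

\begin{proof}
Write $z=\alpha q^++\beta q^-+y$, and put
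$$\delta=e^{i\varphi}\cosh\ell-e^{-2i\varphi}=3\sin^2\varphi+i(2+\cos^2\varphi)\tan\varphi .$$
From the eigenvalues of $T$ we get
$$\ip{Tz}z-\tfrac13(\tr T)\ip zz=-\tfrac23\delta\big(\re(\alpha\overline\beta)+|y|^2\big)-2ie^{i\varphi}\sinh\ell\;\im(\alpha\overline\beta).$$
Our choice of $t$ makes $(1+it)\delta$ purely imaginary. Therefore
$$h(z)=-2(\sin\varphi+t\cos\varphi)\sinh\ell\;\im(\alpha\overline\beta).\qedhere$$
\end{proof}

The next two results are proved in Sections 6 and 7. They hold for all $\varphi\in(0,\pi/6]$.

\begin{lemma}[Technical Lemma I]
$H$ is disjoint from $W_1$.
\end{lemma}

\begin{lemma}[Technical Lemma II]
$H$ is disjoint from $RH$.
\end{lemma}

For a Farey vertex $v=\gamma v_0$, put $H_v=\gamma H$. This is well defined because $TH=H$.

\begin{lemma}[Disjointness Lemma]
The sets $H_v$ are pairwise disjoint. The set $H_v$ meets only the tiles of triangles at $v$. Also, $H\cap\mathcal U=H-\{q^\pm\}$.
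\end{lemma}

\begin{proof}
By Technical Lemma I, $H_v$ misses $W(\sigma)$ when $\sigma$ is the far side of the edge opposite to $v$ in a triangle at $v$. Any side whose closure does not contain $v$ lies in one of these. So
\begin{equation}\label{miss}
H_v\cap W(\sigma)=\emptyset\quad\text{whenever the closure of $\sigma$ does not contain $v$.}
\end{equation}
A triangle which is not at $v$ lies in such a side. This gives the second statement.

Let $v\ne v'$. If $v$ and $v'$ are adjacent, then $(H_v,H_{v'})$ is a translate of $(H,RH)$, and Technical Lemma II applies. Otherwise some edge strictly separates $v$ from $v'$. The sets assigned to its two sides cover $\overline X$. By \eqref{miss}, $H_v$ misses one of them and $H_{v'}$ misses the other. This gives the first statement.

Since $G$ acts properly on $\mathcal U$, we have $q^\pm\notin\mathcal U$. The set $H\cap\mathcal U$ is the union of the compact sets $T^k(H\cap D)$. By \eqref{action}, this union is closed in $H-\{q^\pm\}$. It is also open and nonempty, and $H-\{q^\pm\}$ is connected.
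\end{proof}

\subsection{The blocks and their invariants}

Let $G_0\subset G$ be a torsion-free subgroup of finite index $m$. It is the fundamental group of a compact surface $S$ with $\chi(S)=-m/6$. The boundary components of $S$ correspond to the $G_0$--orbits of Farey vertices. They are represented by conjugates of powers $T^{N_j}$, where $N_j>0$ and $\sum N_j=m$.

Remove from $\mathcal U$ the interiors of all the $H_v$, and take the quotient by $G_0$. We call the result $P$ a \emph{block}. By the Disjointness Lemma, $P$ is a compact manifold with corners. Its boundary consists of a part at infinity and of disjoint \emph{faces}, one for each $j$. Near a face, $P$ is the region $-\epsilon<\theta\le0$ modulo $T^{N_j}$.

\begin{lemma}[Block Lemma]
The following is true.
\begin{enumerate}
\item $P$ is a closed disc bundle over $S$. Near the faces, the fibres are the discs on which $x$ and $\theta$ are constant, and the zero section is $y=0$.
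\item Orient the zero section $S$ so that it is a complex curve near $\partial S$, and let $\nu$ be its oriented normal bundle. Then $TP|_S\cong TS\oplus\nu$ as complex vector bundles. Along $\partial S$ the isomorphism is the one given by the coordinates.
\item $\tau(S)=m\varphi/\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use $a\in[0,1/\sqrt2)$ as the parameter. Everything in subsection \ref{path} depends smoothly on $a$. Write $P_a$ for the block.

When $a=0$ we have $\varphi=\pi/6$, and $G$ preserves the complex line $L=\{z_1=0\}$. This line contains the axis of $T$. The tiles and half-spaces are preimages of subsets of $\overline L$ under orthogonal projection. So $P_0$ is the normal disc bundle of the convex core of $L/G_0$. All three statements hold in this case.

Now let $a$ run through an interval $[0,a_1]$. The tiles vary continuously with $a$. Hence the $P_a$ form a compact manifold with corners, and the projection to $[0,a_1]$ is a submersion on each stratum. Near the face belonging to $T^N$, use the coordinates
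$$\left(\frac x{2N\ell},\ \frac\theta{2N\ell},\ \frac{e^{3i\varphi x/(2\ell)}\,y}{\sqrt{2\cos\theta}}\right).$$
They identify a collar of the face with the product of $\R/\Z$, an interval and the closed unit disc. In these coordinates, the complex structure along the closed geodesic is the standard one for every $a$.

Lift $d/da$ to a vector field which is tangent to the boundary at infinity and which is the product field near the faces. Its flow gives diffeomorphisms $\Phi_a\colon P_0\to P_a$ which are the identity in the collar coordinates. Transporting the bundle structure proves Item 1. Pulling back the complex structures by the maps $\Phi_a$ gives a homotopy which is constant along $\partial S$. This proves Item 2.

The number $\tau(\Phi_aS)$ is continuous in $a$, and it equals $m/6$ when $a=0$. The oriented boundary curves are conjugates of the $T^{N_j}$, or else they are all conjugates of the $T^{-N_j}$. So \eqref{hol} gives
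$$\tau(\Phi_aS)=\frac m6\pm\frac m\pi\Big(\varphi-\frac\pi6\Big),$$
with a sign which is independent of $a$ and of $G_0$.

To find the sign, let $G_0$ be the commutator subgroup of $G$ and let $\varphi=\pi/9$. Then $m=6$, the surface $S$ is a torus with one hole, and the boundary element $T^6$ is pure. Two copies of $P$ can be glued by the map $J_1$ of \eqref{flip}. The result contains a closed surface of genus $2$ with $\tau=2\mp\frac23$. By \eqref{range}, the upper sign is the correct one. This proves Item 3.
\end{proof}

\section{The proof}

A Fuchsian group acting on a totally real plane has $\tau=0$. For $n=2$ its quotient is the normal disc bundle of a Lagrangian surface, so $e=2g-2$. Reversing the orientation of $\Sigma$ changes the sign of $\tau$ and preserves $e$. So we may assume that $0<\tau\le2g-2$.

\subsection{Choosing the block}

Identify the opposite sides of a regular $(4g-2)$--gon by translations. This gives a closed surface of genus $g-1$ with two vertices, which are swapped by the central symmetry. Triangulate the polygon by a centrally symmetric set of diagonals. There are $4(g-1)$ triangles, and by symmetry both vertices have degree
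$$N=6(g-1).$$
Deleting the vertices gives an ideal triangulation, whose universal cover is the Farey triangulation. We obtain a torsion-free subgroup $G_0\subset G$ of index $2N$. It has a presentation
$$G_0=\Big\langle a_1,b_1,\dots,a_{g-1},b_{g-1},A_1,A_2\ \Big|\ \prod_i[a_i,b_i]\,A_1A_2=1\Big\rangle,$$
where $A_j=\gamma_jT^N\gamma_j^{-1}$ for some $\gamma_j\in G$.

Choose
\begin{equation}\label{choice}
\varphi=\frac{\pi\tau}{2N}\in(0,\pi/6].
\end{equation}
By the Block Lemma, the block $P$ has two faces and $\tau(S)=\tau$. The twist of $T^N$ is $e^{-3\pi i\tau/2}$.

\subsection{The case $n=2$}

Here $\tau\in\frac23\Z$, so the twist of $T^N$ is $\pm1$. Let $J_1$ be the map \eqref{flip} for $T$, with $K=1$. The isometry
$$F=\gamma_2J_1\gamma_1^{-1}$$
conjugates $A_1$ to $A_2^{-1}$. It carries $\gamma_1H$ to the half-space opposite to $\gamma_2H$. So $F$ glues one face of $P$ to the other, and the resulting manifold $\overline M$ satisfies the hypotheses of the Gluing Lemma.

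The map $F$ respects the fibres and the zero section. It is holomorphic, so it respects the orientation of the zero section as well. Hence $S$ closes up to an oriented surface $\Sigma$ of genus $g$, and $\overline M$ is a disc bundle over $\Sigma$. By the Gluing Lemma, the holonomy is quasi-Fuchsian. Its Toledo invariant is $\tau(S)=\tau$.

Item 2 of the Block Lemma gives $TM|_\Sigma\cong T\Sigma\oplus\nu$ as complex bundles. By \eqref{chern},
$$-\tfrac32\tau=2-2g+e .$$
This is \eqref{euler}.

\subsection{The case $n\ge3$}

Write $\C^{n,1}=\C^{2,1}\oplus\C^{n-2}$, and put
$$U=e^{iN\varphi}\diag(e^{3iN\varphi},1,\dots,1)\in U(n-2).$$
By \eqref{range} and \eqref{choice},
$$\det U^2=e^{2i(n+1)N\varphi}=e^{\pi i(n+1)\tau}=1 .$$
A diagonal unitary matrix of determinant $1$ is the commutator of a cyclic permutation matrix and a diagonal unitary matrix. Since $g-1\ge1$, there is therefore a homomorphism $G_0\to U(n-2)$ which sends both $A_1$ and $A_2$ to $U$. Let $G_0$ act on $\C^{n,1}$ by the direct sum of this representation and the one from Section 3.

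Orthogonal projection to $\C^{2,1}$ gives a continuous equivariant map between the closed balls. The preimages of the $H_v$ are disjoint half-spaces of the boundary elements. So the block $P$ pulls back to a compact manifold with corners $P'$, which has two faces. It deformation retracts onto $P$ by a retraction preserving the faces.

The twist of $T^N\oplus U$ is
$$V=\diag(e^{-3iN\varphi},e^{3iN\varphi},1,\dots,1).$$
If $K$ swaps the first two coordinates, then $KVK^{-1}=V^{-1}$. Let $\gamma_1$ and $\gamma_2$ act trivially on $\C^{n-2}$. Then $\gamma_2J_K\gamma_1^{-1}$ conjugates $A_1$ to $A_2^{-1}$, and it glues the two faces of $P'$.

Once again $S$ closes up to a surface of genus $g$ with Toledo invariant $\tau$, and the inclusion of this surface is a homotopy equivalence. The Gluing Lemma completes the proof of Theorem \ref{A}.

\subsection{The upper bound for $e$}\label{upper}

We use two published results.
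\begin{itemize}
\item On a minimal compact complex surface with strictly pseudoconvex boundary, the complex structure can be deformed to a Stein structure \cite{BO}.
\item A smoothly embedded closed oriented surface $\Sigma$ of genus $g\ge1$ in a Stein surface satisfies $\Sigma\cdot\Sigma+|c_1[\Sigma]|\le2g-2$ \cite{LM}.
\end{itemize}
A complex hyperbolic disc bundle has strictly pseudoconvex boundary and contains no rational curves. So these results and \eqref{chern} give
$$e+\tfrac32|\tau|\le2g-2 .$$
This completes the proof of Theorem \ref{B}.

The inequality says that $d_\pm\ge0$. Also $c_1[\Sigma]\equiv\Sigma\cdot\Sigma$ modulo $2$, which says that $d_\pm\in\Z$. So the condition in Theorem \ref{C} is necessary.

\subsection{Proof of Corollary \ref{D}}

The components of $\mathrm{Hom}(\pi_1\Sigma,PGL(k,\C))$ are classified by the obstruction, in $\Z/k$, to lifting to $SL(k,\C)$ \cite{L}. For a quasi-Fuchsian representation in $PU(k-1,1)$, the flat projective bundle is the projectivization of $TM\oplus\C$. So the obstruction is $c_1(TM)[\Sigma]=-k\tau/2$ modulo $k$, up to sign. By Theorem \ref{A}, every residue occurs. Finally, convex cocompact representations in $PU(k-1,1)$ are projective Anosov in $PGL(k,\C)$ \cite{GW}.

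\section{Mixing the two signs}

In this section $n=2$. We prove that the condition in Theorem \ref{C} is sufficient. The plan is to attach blocks and their mirror images to a totally real piece.

\subsection{Caps}

Suppose that the boundary elements of a block are pure. Then $\partial/\partial y$ frames $\nu$ along $\partial S$. Let $e(S)$ be the Euler number relative to this framing. The frame $(\partial/\partial x,\partial/\partial y)$ is parallel along $\partial S$. So the Chern--Weil formula and Item 2 of the Block Lemma give
\begin{equation}\label{rel}
e(S)=-\chi(S)-\tfrac32\tau(S).
\end{equation}

Let $Y_0$ be the block from the end of Section 3. Its base is a torus with one hole, its boundary element is pure, and $\tau=2/3$. Let $\lambda$ be the length of its boundary geodesic.

For $k\ge1$, take a surface of curvature $-4$ and genus $k$, with two geodesic boundary components of length $\lambda$. Its Euler characteristic is even. So its holonomy has a lift to $SU(1,1)\subset SU(2,1)$ in which both boundary elements have positive eigenvalues, and hence are pure. The normal disc bundle of this surface has two faces, satisfies \eqref{rel}, and has $\tau=2k$. Glue one of its faces to $Y_0$, and call the result $Y_k$.

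For every $k\ge0$, the base of $Y_k$ has genus $k+1$ and one boundary component. This component is a geodesic of length $\lambda$ with pure holonomy. Equation \eqref{rel} holds, and
$$\tfrac32\tau=3k+1 .$$
We call $Y_k$ a \emph{positive cap}. Its image under complex conjugation is a \emph{negative cap}. Conjugation changes the sign of $\tau$ and preserves the relative Euler number.

We choose coordinates at the face of each cap so that the cap lies in $\theta\le0$. There is an $\epsilon>0$ such that $-2\epsilon\le\theta\le0$ is an embedded collar in every cap. For $k\ge1$ this follows from the collar lemma for hyperbolic surfaces.

\subsection{The real piece}

Let $S'$ be a compact surface of curvature $-1$ whose boundary components are geodesics of length $\lambda$. Let its holonomy group $G'$ act on the real plane $\R\mathbf H^2\subset X$. The boundary elements are pure.

Let $\Pi$ be the orthogonal projection of $\overline X$ onto the closure of $\R\mathbf H^2$. Over $\R\mathbf H^2$ it is a closed disc bundle, and each ideal point of $\R\mathbf H^2$ is its own preimage. Let $P'$ be the resulting disc bundle over $S'$. Since $S'$ is Lagrangian,
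\begin{equation}\label{real}
\tau(S')=0,\qquad e(S')=-\chi(S').
\end{equation}
Here the framing along the boundary is $\partial/\partial\theta$.

About a boundary axis, choose coordinates in which $\R\mathbf H^2$ is given by $\theta=0$ and $y\in\R$, with $S'$ on the side $y\ge0$. We can do this for either direction of the axis. The preimage of the axis under $\Pi$ is $\{\re y=0\}$. We have $\overline X-\{q^\pm\}=\R\times B$, where
$$B=\{(\theta,y):\ |\theta|\le\pi/2,\ |y|^2\le2\cos\theta\}$$
is a smooth convex body. For $0\le\psi\le\pi/2$, define
$$K_\psi=\{(\theta,y)\in B:\ (\theta+\epsilon)\cos\psi+(\re y)\sin\psi\le0\}.$$
Thus $K_0=\{\theta\le-\epsilon\}$ and $K_{\pi/2}=\{\re y\le0\}$.

None of the $K_\psi$ contains the point $(0,\sqrt2)$. By isotopy extension, there is a diffeomorphism $f$ of $B$ which carries $K_0$ to $K_{\pi/2}$, is isotopic to the identity, and is supported away from $(0,\sqrt2)$. Hence there is a number $w$, depending only on $\epsilon$, such that $\Pi$ maps $\R\times(K_0\cup\operatorname{supp}f)$ into the closure of the $w$--neighbourhood of the half-plane $y\le0$.

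Suppose that the boundary components of $S'$ have disjoint embedded collars of width greater than $w$. Then the $G'$--translates of these neighbourhoods are disjoint. Remove the regions $\theta<-\epsilon$, one for each boundary component, from the compactified quotient $(X\cup\Omega)/G'$. Call the result $P''$. The maps $\mathrm{id}\times f$ define a diffeomorphism from $P''$ to $P'$.

\begin{lemma}\label{wide}
There is a $g_0$ with the following property. For $1\le j\le6$ and $g'\ge g_0$, there is a surface $S'$ as above, of genus $g'$ and with $j$ boundary components, whose collars have width greater than $w$.
\end{lemma}

\begin{proof}
Take a closed hyperbolic surface with a non-separating simple geodesic of length $\lambda$. Cyclic subgroups of surface groups are separable \cite{Sc}. So this geodesic lifts to a geodesic $c$, in some finite cover, which has an embedded collar of width greater than $w$ on each side.

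Take a further cover of degree $4$ in which $c$ has four lifts with connected complement. Cutting along these lifts gives a connected surface with eight boundary components and disjoint wide collars. Keep $j$ of the components. To the others glue a connected hyperbolic surface with matching boundary lengths. The genus of this last surface can be any positive integer.
\end{proof}

\subsection{The end of the proof}

Let $C=3g_0+10$, and suppose that $e\ge C-g$. Then
$$d_++d_-=2g-2-e\le3(g-g_0)-12 .$$
If $d_+=d_-=0$, we use a Fuchsian group on a real plane. Otherwise, write each of $d_+$ and $d_-$ as a sum of at most three numbers of the form $3k+1$, with $k\ge0$. Take the corresponding positive caps for $d_+$ and negative caps for $d_-$.

There are $j\le6$ caps, and their total genus is at most $(d_++d_-+12)/3\le g-g_0$. Use Lemma \ref{wide} to choose $S'$ with $j$ boundary components, so that the total genus becomes $g$.

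Trim each cap to $\theta\le-\epsilon$, and glue it to a face of $P''$ by the identity map in our coordinates. We choose the direction of each axis so that the orientations of the base surfaces fit together. The Gluing Lemma applies to the result.

The base surfaces meet along the axes and form a closed surface of genus $g$. Its Toledo invariant is the sum of the contributions of the pieces, namely $\frac23(d_+-d_-)=\tau$.

After we identify $P''$ with $P'$, each gluing map takes fibres to fibres, by a diffeomorphism of discs which does not depend on $x$. So the glued manifold is a disc bundle, and the relative Euler numbers add. By \eqref{rel} and \eqref{real}, the Euler number is $2g-2-d_+-d_-=e$. This proves Theorem \ref{C}.

\section{Technical Lemma I}

\subsection{Some formulas}

The functions $s$ and $t$ of \eqref{st} are increasing on $0<u\le1/\sqrt3$. Hence
\begin{equation}\label{bounds}
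0<s\le\frac1{\sqrt3},\qquad 0<t\le\frac{3\sqrt3}{11}<\frac12,\qquad st\le\frac3{11}.
\end{equation}
Put $\kappa=2ab\in[0,1]$ and $c=1-st/3$. Put also
$$Q(z)=-\ip{Tz}z=\ip{Ez}z+2\ip{Ez}p\ip pz .$$
Since $\tr T=3+is$, equation \eqref{hdef} becomes
\begin{equation}\label{hQ}
h(z)=\re Q-t\im Q+c\ip zz .
\end{equation}

Let $z=(1,z_1,z_2)\in\overline X$, and let $r^2=|z_1|^2+|z_2|^2$. Set $\xi_1=\overline\zeta z_1$ and $\xi_2=\zeta z_2$, and define
$$w=a\xi_1+b\xi_2,\qquad \eta=b\xi_1-a\xi_2,\qquad \mu=a\xi_1-b\xi_2 .$$
Then
$$|w|^2+|\eta|^2=r^2\le1,\qquad |\mu|\le r,\qquad \mu=-\sqrt3\,sw+\kappa\eta,$$
$$|\xi_1|^2-|\xi_2|^2=-\sqrt3\,s\,(|w|^2-|\eta|^2)+2\kappa\re(\eta\overline w).$$
In the notation of \eqref{wj},
$$w_1=w,\qquad w_0=-\tfrac12w+\tfrac{\sqrt3}2i\mu,\qquad w_2=-\tfrac12w-\tfrac{\sqrt3}2i\mu,$$
and
$$Q=-1+\zeta|\xi_1|^2+\overline\zeta|\xi_2|^2+\tfrac23(2-w_2)(2-\overline w_0).$$
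Taking real and imaginary parts, we find
\begin{equation}\label{ReQ}
\re Q+\ip zz=\tfrac23\big|2+\tfrac12w\big|^2-2+\tfrac12(r^2-|\mu|^2)
\end{equation}
and
\begin{align}
\im Q&=\tfrac{\sqrt3}2(|\xi_1|^2-|\xi_2|^2)+\tfrac2{\sqrt3}\re\big(\mu(2+\tfrac12\overline w)\big)\notag\\
&=s\big(\tfrac32|\eta|^2-\tfrac52|w|^2-4\re w\big)+\tfrac{4\kappa}{\sqrt3}\re\big(\eta(1+\overline w)\big).\label{ImQ}
\end{align}

\subsection{The estimate}

Suppose that $z\in W_1$. Then $\re w\ge1/2$. Since $c\le1$ and $\ip zz\le0$, equation \eqref{ReQ} gives
$$\re Q+c\ip zz\ \ge\ \tfrac23\big(\tfrac94\big)^2-2=\tfrac{11}8 .$$

We have $|w|^2\ge1/4$ and $|\eta|^2\le3/4$. So the coefficient of $s$ in \eqref{ImQ} is at most $\frac98-\frac58-2=-\frac32$. Also
$$|\eta|\,|1+w|\le\sqrt{1-|w|^2}\,(1+|w|)\le\tfrac{3\sqrt3}4 .$$
Therefore $\im Q\le3-\frac32s$.

If $u\le1/2$, then $t\le3/7$, and so $t\im Q\le9/7$. If $u\ge1/2$, then $s\ge2/5$ and $t<1/2$, and so $t\im Q\le6/5$. Both bounds are less than $11/8$. By \eqref{hQ}, $h(z)>0$. This proves Technical Lemma I.

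\section{Technical Lemma II}

We show that $h(z)+h(Rz)>0$ whenever $z\ne0$ and $\ip zz\le0$. The vectors
$$f_1=(1,2a,2b)/\sqrt3,\qquad f_2=(0,b,-a)$$
form an orthonormal basis of $p^\perp$. Write $z=\alpha p+y$, with $y=y_1f_1+y_2f_2$. Then $Rz=\alpha p-y$, and $|\alpha|\ge|y|$. We have
$$\ip{Tz}z+\ip{TRz}{Rz}=\ip{Ez}{Rz}+\ip{ERz}z=2|\alpha|^2\ip{Ep}p-2\ip{Ey}y .$$
Using \eqref{mean}, we compute
$$\ip{Ef_1}{f_1}=-1-2is,\qquad \ip{Ef_2}{f_2}=-\tfrac12+\tfrac32is,\qquad \ip{Ef_1}{f_2}=\ip{Ef_2}{f_1}=i\kappa .$$
Substituting in \eqref{hQ} gives
\begin{align*}
\tfrac12\big(h(z)+h(Rz)\big)={}&\big(\tfrac12-\tfrac16st\big)\big(|\alpha|^2-|y|^2\big)\\
&+\big(\tfrac12+\tfrac32st\big)|y_1|^2+(1-2st)|y_2|^2-2t\kappa\re(y_1\overline y_2).
\end{align*}

The first line on the right is non-negative, and it is positive when $y=0$. The second line is a positive definite form in $(y_1,y_2)$. Indeed, by \eqref{bounds} its diagonal coefficients are at least $1/2$ and $5/11$, and
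$$\frac12\cdot\frac5{11}>\frac{27}{121}\ge t^2\kappa^2 .$$
So $h(z)$ and $h(Rz)$ cannot both be non-positive. This proves Technical Lemma II.

\end{document}
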